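\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{LARGE GENUS MAP ENUMERATION AND THE INSTANTON FORMULA FOR GENERAL MULTI-MATRIX MODELS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hermitian multi-matrix integrals enumerate maps that carry a spin system. Outside a few special cases no spectral curve or integrable hierarchy is known for them, and even their planar generating functions have not been computed. This paper determines the large genus behavior of the generating functions $E_g(x)$ for any number of matrices, positive couplings and any mixture of valences, under a generic nondegeneracy condition. For every sufficiently small 't Hooft parameter $x>0$ we prove that $E_g(x)$ is asymptotic to a constant times $\Gamma(2g-\frac52)A(x)^{-2g}$. Here $A(x)$ is the action of a rank one instanton, and the constant is given by its one-loop factor. This is the formula that Mari\~no, Schiappa and Weiss predicted for a single matrix. We also obtain an asymptotic equivalent, constant included, for the weighted number of maps of genus $g$ whose number of faces is a small positive multiple of $g$. The proof splits one GUE matrix off the model and isolates its dominant eigenvalue algebraically.
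\end{abstract}

{\bf keywords:} random matrices, multi-matrix models, map enumeration, high genus, instantons, large order asymptotics, spin systems

\tableofcontents

\section{Introduction}

The subject of this paper is the growth, as the genus tends to infinity, of the generating functions that matrix integrals attach to maps. We show that it obeys one asymptotic law, whatever the valences and whatever the spin system on the map. Section \ref{motivation} sets up the models and the question. Section \ref{key} describes the ideas of the proof, and Section \ref{results} states the results.

\subsection{Motivation}\label{motivation}

Fix $d\ge1$, a symmetric positive definite $d\times d$ matrix $K$ with positive entries, and a nonzero noncommutative polynomial
\[
W=\sum_{j=3}^J W_j,\qquad W_j(X)=\sum_{a_1,\dots,a_j=1}^d w_{a_1\dots a_j}X_{a_1}\cdots X_{a_j},\qquad w_{a_1\dots a_j}\ge0 .
\]
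The {\it potential} is $V(X)=\frac12\sum_{a,b}(K^{-1})_{ab}X_aX_b-W(X)$. Let $X_1,\dots,X_d$ be centered Gaussian Hermitian $N\times N$ matrices with $\E (X_a)_{ij}(X_b)_{kl}=K_{ab}\delta_{il}\delta_{jk}$. The normalized expansion of $\int e^{-\Tr V/\hbar}dX$ at the origin is the formal series
\[
Z_N=\E\exp\big(t^{-2}\Tr W(tX)\big),\qquad \hbar=t^2 .
\]

Take $n_j$ labelled vertices of valence $j$, each with its half-edges numbered in cyclic order. A {\it ribbon graph} $G$ is a perfect matching of the half-edges, and a {\it map} is a connected ribbon graph. Assign a {\it spin} in $\{1,\dots,d\}$ to each half-edge and put
\[
w(G)=\frac1{\prod_j n_j!}\sum_{\rm spins}\ \prod_{\rm vertices}w_{a_1\dots a_j}\prod_{\rm edges}K_{ab}.
\]
The {\it size} $|U|$ of a set of vertices is the sum of $j/2-1$ over its members. A map of genus $g$ with $F$ faces has size $m=2g-2+F$. Let $\kappa_{g,F}$ be the total weight of these maps. Wick's formula gives \cite{BIZ}
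\begin{gather*}
\log Z_N=\sum_{m\ge1}\hbar^mP_m(N)=\sum_{g\ge0}\hbar^{2g-2}E_g(N\hbar),\\
P_m(N)=\sum_{2g-2+F=m}\kappa_{g,F}N^F,\qquad E_g(x)=\sum_{F\ge1}\kappa_{g,F}x^F .
\end{gather*}
The variable $x=N\hbar$ is the 't Hooft parameter. The link between such series and convergent matrix integrals was made rigorous, at weak coupling, in \cite{EM} for one matrix and in \cite{GM,MS} for several.

For $d=1$, Ercolani and Waters \cite{EW} use the Toda and string equations to express each $E_g$ in a form independent of the valences. They also study the counts at fixed genus. This leaves two questions. How does $E_g$ depend on $g$? And does anything universal remain for $d>1$, where those equations are lost?

Physics suggests an answer to the first. Shenker \cite{She} and David \cite{Dav} argued that $E_g$ grows like $(2g)!$, at a rate set by the tunnelling of one eigenvalue. Mari\~no, Schiappa and Weiss \cite{MSW} turned this into a precise formula for one matrix. They derived it from an assumed dispersion relation and tested it numerically. We prove its leading order at weak coupling, for every $d$, and so obtain an answer to the second question as well.

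\subsection{Key Ingredients}\label{key}

The maps that dominate $E_g(x)$ have $F$ proportional to $g$, so we need $P_m(N)$ with $N$ proportional to $m$. For fixed $N$, Lipatov's method \cite{Lip} estimates the coefficients of $Z_N$, and connectivity plays no role. For $N\asymp m$ the disconnected graphs outweigh the connected ones superexponentially, and the logarithm becomes the main difficulty.

\subsubsection{An Auxiliary GUE Matrix}
We write $K=B+\delta\one\one^T$, where $\one=(1,\dots,1)^T$. This colors a small fraction of the edges red and the others blue, much as in the sprinkling method for random graphs \cite{AKS}. The red edges are the Wick contractions of a single GUE matrix $Y$. The blue edges form a giant cluster, which enters as a symmetric polynomial of large degree in the eigenvalues of $Y$.

\subsubsection{A Dominant Eigenvalue}
We keep only those monomials of this polynomial in which one eigenvalue carries more than half of the degree. Attaching the rest of the map, connectivity included, amounts to applying an invariant differential operator. Such an operator cannot raise the degree in any eigenvalue, and for this reason the discarded monomials stay negligible. What remains is the diagram expansion around a rank one matrix, which can be summed.

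\subsubsection{From Integer $N$ to Fixed Genus}
These steps require $N$ to be an integer. To extract one coefficient of $P_m$ we also need a bound at complex $N$. It comes from exhibiting a Harer--Zagier polynomial as an exact factor in almost every term.

\section{Statement of Results}\label{results}

We write $V$ and $W$ also for the functions on $\mathbb R^d$ obtained from commuting variables.

\begin{defn}
Let $A_0$ be the least critical value of $V$ on $(0,\infty)^d$. An {\rm instanton} is a critical point $\xi\in(0,\infty)^d$ with $V(\xi)=A_0$.
\end{defn}

Instantons exist and $A_0>0$ (Lemma \ref{variational}). Throughout we assume
\begin{equation}\label{ND}
\Delta_\xi:=\big|\det\big(1-KW''(\xi)\big)\big|\ne0\quad\text{for every instanton }\xi .
\end{equation}
There are then finitely many instantons. Condition \eqref{ND} always holds when $d=1$. For any $W$ it holds for almost every $K$, by Sard's theorem, since $(\xi,K)\mapsto\xi-K\nabla W(\xi)$ is a submersion for $\xi\in(0,\infty)^d$.

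Let $T_{ab}(\xi)$ be the total weight of a vertex with a marked corner, where the two half-edges of that corner have spins $a,b$ in this order and every other half-edge of spin $c$ carries a factor $\xi_c$. Then $T\xi=T^T\xi=\nabla W(\xi)$, so $KT\xi=\xi$ at an instanton. We set
\[
\beta_\xi=\frac{\xi^TK^{-1}\xi}{\det'(1-KT(\xi))},
\]
where $\det'$ omits the zero eigenvalue. Section \ref{action} shows that this eigenvalue is simple and that $\beta_\xi>0$.

For each $N$, the tuples $(\xi_1\Pi,\dots,\xi_d\Pi)$ with $\Pi$ a rank one orthogonal projection form a critical manifold of $\Tr V$. The {\it one-instanton series} $\mathcal I_\xi$ is the formal Laplace expansion of $\int e^{-\Tr V/\hbar}dX$ along this manifold, divided by the expansion at the origin. We drop the factor $\pm i$ that comes from the one unstable direction.

\begin{theorem}\label{T1}
The one-instanton series has the form
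\[
\mathcal I_\xi=\frac{(\beta_\xi/\hbar)^{N-1}}{\Gamma(N)\sqrt{\Delta_\xi}}\,e^{-A_0/\hbar}\exp\sum_{k\ge1}\hbar^kQ_k(N),
\]
where $Q_k(N)=a_kN^{k+1}+b_kN^k+\cdots$ is a polynomial of degree at most $k+1$. The series in
\[
A_\xi(x)=A_0+x\log\frac x{\beta_\xi}-x-\sum_{k\ge1}a_kx^{k+1},\qquad
S_\xi(x)=\frac{\sqrt x}{\beta_\xi\sqrt{2\pi\Delta_\xi}}\exp\sum_{k\ge1}b_kx^k
\]
have positive radius of convergence.
\end{theorem}

By Stirling's formula, $\mathcal I_\xi=\hbar^{1/2}S_\xi(x)e^{-A_\xi(x)/\hbar}(1+O(\hbar))$ formally at fixed $x=N\hbar$. Thus $A_\xi$ is the large $N$ instanton action and $S_\xi$ is its one-loop factor. The differences $A_\xi-A_{\xi'}$ are analytic at $0$, so one of the functions $A_\xi$ is least for all small $x>0$. Call it $A$, and let $S$ be the sum of the $S_\xi$ over the instantons with $A_\xi\equiv A$. Finally put
\[
D=\gcd\{j-2:W_j\neq0\},\qquad \chi=\begin{cases}1,&D\text{ odd},\\2,&D\text{ even}.\end{cases}
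\]
When $D$ is even, $V$ is even, and $\chi$ accounts for the critical points $-\xi$.

\begin{theorem}\label{T2}
There is $x_0>0$ such that, for every $0<x<x_0$,
\[
E_g(x)\sim\frac{\chi\,S(x)}{\pi}\,\frac{\Gamma(2g-\frac52)}{A(x)^{2g-5/2}}\qquad\text{as }g\to\infty .
\]
\end{theorem}

In particular the genus expansion diverges, and its Borel transform has radius of convergence exactly $A(x)$. Theorem \ref{T2} follows from an estimate for the individual counts. Put $H(x)=-(x\partial_x)^2\log A(x)$. This is positive for small $x$, so $-xA'(x)/A(x)$ increases from $0$ there.

\begin{theorem}\label{T3}
There is $\alpha_0>0$ with the following property. Let $g\to\infty$ with $F/g$ in a compact subset of $(0,\alpha_0)$, and let $x$ be the small solution of $-xA'(x)/A(x)=F/2g$. If $D$ divides $4g-4+2F$ then, uniformly,
\[
\kappa_{g,F}\sim\frac{D\,S(x)}{\pi\sqrt{4\pi gH(x)}}\;\frac{\Gamma(2g-\frac52)}{A(x)^{2g-5/2}\,x^{F}} .
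\]
Otherwise $\kappa_{g,F}=0$.
\end{theorem}

So $\kappa_{g,F}\sim c(F/g)\,g^{2g-7/2}e^{gf(F/g)}$ for analytic functions $c$ and $f$. The exponent $-7/2$ depends neither on the valences nor on the spin system.

We illustrate the results with $r$ independent Ising models on the vertices of a trivalent map. The spins are $a\in\{\pm1\}^r$, and
\[
K_{ab}=\prod_{i=1}^r\frac{1+\lambda a_ib_i}2,\qquad W=\frac13\sum_aX_a^3 .
\]
For $r\ge3$ we know of no closed form even for $E_0$. The instantons point in the directions that maximize $W$ on $\xi^TK^{-1}\xi=1$. If $0<\lambda<\frac12$, the $L^2\to L^3$ hypercontractive inequality \cite{Bon} shows that $\xi=\one$ is the only one. The theorems apply with $D=1$ and
\[
A_0=\frac{2^r}6,\qquad \beta=2^r\prod_{k=1}^r(1-\lambda^k)^{-\binom rk},\qquad \Delta=\prod_{k=1}^r(1-2\lambda^k)^{\binom rk}.
\]

\begin{rem}
The setting contains the ferromagnetic Ising and Potts models at any temperature and field where \eqref{ND} holds. It also contains independent GUE matrices ($K=I$) when each nonzero $W_j$ has all its coefficients positive. Indeed, for small $s>0$ the variables $(I+s\one\one^T)X$ have a covariance with positive entries, and the coefficients of $W$ stay positive.
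\end{rem}

\begin{rem}
The constants $x_0$ and $\alpha_0$ depend on the model and are small. We do not reach the radius of convergence of $E_g$, and we do not treat couplings of both signs.
\end{rem}

\subsection{Other Approaches to Large Genus}

Budzinski and Louf counted triangulations \cite{BL1} and bipartite maps with prescribed degrees \cite{BL2} with genus proportional to size. Their results cover the whole range of that ratio, but hold up to a factor $e^{o(g)}$ and involve no spins. Asymptotic equivalents are known for maps with one face \cite{ACCR,EFLW}. For the Ising model on trivalent maps, \cite{BCL} derives a recurrence and inequalities from the KP hierarchy.

For topological recursion, \cite{BEG} proves an upper bound of order $C^g(2g)!$. Sharp large genus asymptotics are known for intersection numbers \cite{Agg,EGGGL}. For $N=1$, where faces carry no weight, Borinsky, Meroni and Wiesmann \cite{BMW} express the number of edge-colored regular graphs through the critical points of $V$.

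To our knowledge Theorems \ref{T2} and \ref{T3} are the first sharp large genus results for matrix models that are not exactly solvable.

\subsection{Outline}

Section \ref{background} collects estimates for $N=1$ and a comparison with general $N$. Section \ref{reduction} reduces $P_m(N)$ to diagrams around a rank one matrix. Section \ref{effective} sums these diagrams, proves Theorem \ref{T1} and evaluates $P_m(N)$. Section \ref{enumeration} proves Theorems \ref{T2} and \ref{T3}. A variational lemma is proved in Appendix \ref{app}.

\section{Background}\label{background}

Below, $m$ is large, and $c,C$ are positive constants that do not depend on $m$, $N$ or $\varepsilon$. Put
\[
M_m=(m/eA_0)^m,\qquad M_0=1.
\]
A quantity is {\it negligible} if it is $O(e^{-cm}M_m)$ uniformly over the integers $1\le N\le\varepsilon m$, once $\varepsilon$ is small enough. A negligible quantity remains so when multiplied by $e^{C\sqrt{Nm}}$.

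A set of vertices $U$ has between $2|U|$ and $6|U|$ half-edges. We write $\partial U$ for the number of edges leaving $U$, and $c(G)$ for the number of components of $G$.

\subsection{The Scalar Model}

For $u\in\mathbb R^d$ let $|u|=(|u_1|,\dots,|u_d|)$, and define
\[
\psi(u)=\inf_{\tau>0}\big(\tau^{-2}W(\tau|u|)-2\log\tau\big),\qquad \phi(u)=\psi(u)-\tfrac12u^TK^{-1}u .
\]

\begin{lem}\label{variational}
Instantons exist, $A_0>0$, and $\max\phi=-1-\log A_0$. The maximum is attained exactly at the points $\pm\xi/\sqrt{A_0}$ with $\xi$ an instanton, and there the minimizing $\tau$ is $\sqrt{A_0}$. Under \eqref{ND} these maxima are nondegenerate.
\end{lem}

The proof is in Appendix \ref{app}.

\begin{lem}\label{cuts}
Let $0<\eta,\lambda\le\frac12$. Summing over all ribbon graphs of size $m$,
\[
\sum_Gw(G)16^{c(G)}\le m^CM_m,\qquad
\sum_Gw(G)\sum_{\eta m\le|U|\le(1-\eta)m}\lambda^{\partial U}\le m^Ce^{(3\lambda-\eta\log(1/\eta))m}M_m .
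\]
\end{lem}

\begin{proof}
For $k\in\frac12\mathbb N$ let $h_k(\xi)=[t^{2k}]\exp(t^{-2}W(t\xi))$. It has nonnegative coefficients and degree at most $6k$, and $h_k(\sqrt k|u|)\le k^ke^{k\psi(u)}$. For Gaussian $\xi$ with covariance $K$, Lemma \ref{variational} therefore gives $\E h_k(|\xi|)\le C(1+k)^{d/2}M_k$. The first sum is $[\hbar^m]Z_1^{16}$, and $M_kM_l\le M_{k+l}$. This proves the first bound.

The terms with $|U|=k$ in the second sum add up to $\E h_k(\xi)h_{m-k}(\xi')$, where $\xi,\xi'$ have covariance $K$ and cross-covariance $\lambda K$. Their joint density is at most $C$ times that of two independent vectors with covariance $(1+\lambda)K$. So these terms total at most $m^C(1+\lambda)^{3m}M_kM_{m-k}$. Finally $M_kM_{m-k}\le\eta^{\eta m}M_m$.
\end{proof}

\subsection{Colors and Rematching}

For $\delta>0$ put
\[
B=K-\delta\one\one^T,\qquad \rho=\frac\delta{\max K_{ab}},\qquad \eta=\frac\rho{48},\qquad \lambda=\delta+\frac\delta{\min K_{ab}} .
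\]
Fix $\delta$ so small that $B$ is positive definite with positive entries, $\lambda\le\frac12$, and $3\lambda<\eta\log(1/\eta)$.

A {\it colored graph} is a ribbon graph with spins whose edges, and hence half-edges, are blue or red. In its weight, $K_{ab}$ is replaced by $B_{ab}$ on a blue edge and by a factor $\sqrt\delta$ on each half of a red edge. Summing over spins and colors gives back $w(G)$. To {\it rematch} some edges is to cut them and pair their halves again, red with red and blue with blue.

The next lemma shows that face weights cost at most a factor $e^{C\sqrt{Nm}}$.

\begin{lem}\label{rematch}
Fix vertices with at most $10m$ cyclically ordered half-edges, the spins and colors of these half-edges, and a subset $\mathsf L$ of them. For a matching $\alpha$ that respects colors, let $b(\alpha)$ be the product of the $B_{ab}$ over its blue edges. Let $F_{\mathsf L}(\alpha)$ and $c_{\mathsf L}(\alpha)$ count faces and components after the edges with both halves in $\mathsf L$ are deleted.

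Suppose that $f\ge0$ satisfies $f(\alpha)\le\Lambda^kf(\alpha')$ whenever $\alpha'$ arises by rematching $k$ edges whose removal disconnects no component of $\alpha$. Then, for all real $N>0$ and with $C$ depending on $\Lambda$,
\[
\sum_\alpha b(\alpha)f(\alpha)N^{F_{\mathsf L}(\alpha)-c_{\mathsf L}(\alpha)}\le e^{C\sqrt{Nm}}\sum_\alpha b(\alpha)f(\alpha).
\]
\end{lem}

\begin{proof}
Let $F_{\mathsf L}-c_{\mathsf L}=k$. In the graph left after the deletion, cut the $k$ edges of a spanning forest of the dual. Each component stays connected and now has a single face. The cut edges are noncrossing chords of these faces. They can be rematched in at least $k!/2^k$ ways, and each result $\alpha'$ satisfies $b(\alpha)f(\alpha)\le C^kb(\alpha')f(\alpha')$.

Given $\alpha'$, there are at most $\binom{5m}k$ choices for the rematched edges, and then at most $4^k$ noncrossing chord systems. So the terms with this $k$ total at most $(CNm)^k/k!^2$ times $\sum_\alpha b(\alpha)f(\alpha)$. Now sum over $k$.
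\end{proof}

\section{Reduction to the One-Instanton Sector}\label{reduction}

\subsection{Typical Graphs}

A {\it cluster} is a component of the blue subgraph, together with its red half-edges. A {\it giant} is a cluster of size greater than $(1-\eta)m$ with at least $\rho m/2$ red half-edges. A graph of size $m$ has at most one giant.

Let $0<\theta\le\eta$ be a constant, to be fixed in Section \ref{descent}. Choose $0<\lambda'\le\frac12$ and $0<\gamma\le\theta$ with $3\lambda'+\gamma\log(1/\lambda')<\theta\log(1/\theta)$. A colored graph of size $m$ is {\it typical} if it has a giant and
\begin{equation}\label{expander}
\partial U>\gamma m\qquad\text{whenever}\quad\theta m\le|U|\le(1-\theta)m .
\end{equation}
Let $\partial_BU$ count the blue edges leaving $U$, and define
\[
f(G)=\mathbf 1_{\{\text{fewer than $\rho m$ red half-edges}\}}+\sum_{\eta m\le|U|\le(1-\eta)m}\delta^{\partial_BU}+\sum_{\theta m\le|U|\le(1-\theta)m}(\lambda')^{\partial U-\gamma m}.
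\]
Rematching any $k$ edges changes $f$ by a factor at most $C^k$.

\begin{lem}\label{typical}
Every atypical graph has $f(G)\ge1$, and $\sum_Gw(G)f(G)=O(e^{-cm}M_m)$. The atypical colored maps make a negligible contribution to $P_m(N)$.
\end{lem}

\begin{proof}
Suppose $f(G)<1$. Then \eqref{expander} holds. No union of clusters has size in $[\eta m,(1-\eta)m]$, so some cluster has size greater than $(1-\eta)m$. At most $6\eta m=\rho m/8$ half-edges lie outside it, so it is a giant.

Given the graph and the spins, the edges are red independently with probabilities $\delta/K_{ab}\ge\rho$. There are at least $m$ edges, so Chernoff's bound handles the first term of $f$. The average of $\delta^{\partial_BU}$ over the colors is at most $\lambda^{\partial U}$, so Lemma \ref{cuts} handles the other two. The last assertion follows from Lemma \ref{rematch} with $\mathsf L=\emptyset$.
\end{proof}

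\subsection{The Dominant Eigenvalue}

Write $X_a=X_a^B+\sqrt\delta\,Y$, where $X^B$ has covariance $B$ and $Y$ is an independent GUE matrix with $\E|Y_{ij}|^2=1$. For a partition $\mu$ with $\ell(\mu)$ parts let $p_\mu(Y)=\prod_i\Tr Y^{\mu_i}$. Integrating over $X^B$ gives $Z_N=\E e^{\cF(Y)}$, where
\[
\cF(Y)=\sum_{\text{clusters }\cC}w(\cC)\,t^{2|\cC|}N^{F_0}p_\mu(Y).
\]
Here $F_0$ counts the faces of $\cC$ with no red half-edge, and the parts of $\mu$ count the red half-edges in the other faces.

Let $\cC$ be a giant with $q=|\mu|$ red half-edges. The colored maps of size $m$ with this giant contribute $w(\cC)N^{F_0}\cL(p_\mu)$ to $P_m(N)$, where
\[
\cL(p)=[t^{2m-2|\cC|}]\,Z_N^{-1}\,\E\big[p(Y)e^{\cF(Y)}\big].
\]
Gaussian integration by parts gives
\[
\cL(p)=\sum_a\E[\cD_ap].
\]
The operator $\cD_a$ is obtained by substituting $\partial_Y$ for $\tilde Y$ in the degree $a$ part of $[t^{2m-2|\cC|}]Z_N^{-1}\E e^{\cF(Y+\tilde Y)}$. Graphically, it attaches the rest of the map to $a$ red half-edges of the giant. Hence $\cD_a$ sends each $p_\nu$ to a nonnegative combination of products of traces. Only the values $a\le6\eta m\le q/4$ with $q-a$ even occur.

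\begin{lem}\label{mass}
Let $\cC$ run over giants, and $\nu$ over partitions of $q$ with $\ell(\nu)\le\ell(\mu)$. Then
\[
\sum_\cC w(\cC)N^{F_0}4^{\ell(\mu)}\max_\nu\sum_a(\cD_ap_\nu)(I_N)\,(q-a-1)!!\ \le\ e^{C\sqrt{Nm}}M_m .
\]
\end{lem}

\begin{proof}
Regard the parts of $\nu$ as vertices, and let $\mathsf L$ be the set of their $q$ half-edges. The sum over $a$ counts the ways to add vertices of total size $m-|\cC|$ and to match all half-edges so that every component meets $\mathsf L$. Each way has the factor $N^{F_{\mathsf L}}$, and $c_{\mathsf L}\le\ell(\mu)$.

Apply Lemma \ref{rematch} to the indicator that every component meets $\mathsf L$. The sum over $a$ is then at most $N^{\ell(\mu)}e^{C\sqrt{Nm}}$ times the weight, without face factors, of all completions of $\cC$ to a map. That weight depends only on $q$ and $|\cC|$.

Apply the lemma again, to the blue edges of $\cC$ and the indicator of connectivity. This replaces $(4N)^{F_0+\ell(\mu)}$ by $4Ne^{C\sqrt{Nm}}$. What is left is at most $\sum_Gw(G)\le m^CM_m$.
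\end{proof}

Expand $p_\mu$ in the eigenvalues $y_1,\dots,y_N$ of $Y$. Let $p_\mu^+$ be the sum of the monomials in which some exponent exceeds $q/2$, and let $p_\mu^-=p_\mu-p_\mu^+$.

\begin{prop}\label{dominant}
The sum over giants $\sum_\cC w(\cC)N^{F_0}|\cL(p_\mu^-)|$ is negligible.
\end{prop}

\begin{proof}
At most one exponent can exceed $q/2$. Hence
\[
p_\mu^+=\sum_I\sum_{k=1}^Ny_k^{\mu(I)}\prod_{i\notin I}\big(\Tr Y^{\mu_i}-y_k^{\mu_i}\big),
\]
where $I$ runs over the sets of parts whose sum $\mu(I)$ exceeds $q/2$. Expanding the products shows that $p_\mu^-=\sum_\nu c_\nu p_\nu$ with $\ell(\nu)\le\ell(\mu)$ and $\sum|c_\nu|\le1+3^{\ell(\mu)}\le4^{\ell(\mu)}$.

Let $\mathsf d(y)=\prod_{i<j}(y_i-y_j)$. For invariant polynomials $Q$ and $p$, Harish-Chandra's formula \cite{HC} states that $Q(\partial_Y)p=\mathsf d^{-1}Q(\partial_y)(\mathsf d\,p)$ on diagonal matrices. So $\cD_a$ does not raise the degree in any $y_i$. Therefore $\cD_ap_\mu^-$ is homogeneous of degree $q'=q-a\ge3q/4$, and all its exponents are at most $q/2\le2q'/3$. The absolute values of its coefficients sum to at most $\sum_\nu|c_\nu|(\cD_ap_\nu)(I_N)$.

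Let $\lambda_1\ge\lambda_2$ be the two largest of the $|y_i|$, and put $R=(\lambda_1^2+\lambda_2^2)^{1/2}$. Each monomial of $\cD_ap^-_\mu$ is bounded by
\[
\lambda_1^{2q'/3}\lambda_2^{q'/3}\le(3R/4)^{q'} .
\]
The function $R$ is $1$-Lipschitz in the Hilbert--Schmidt norm, and $\E R\le C\sqrt N$. Gaussian concentration gives $\mathbb P(R>C\sqrt N+s)\le e^{-s^2/2}$. By Minkowski's inequality,
\[
\E R^{q'}\le\big(C\sqrt N+(q'!!)^{1/q'}\big)^{q'}\le e^{C\sqrt{Nm}}(q'-1)!! .
\]
Since $q'\ge3\rho m/8$, Lemma \ref{mass} bounds the whole sum by $(3/4)^{3\rho m/8}e^{C\sqrt{Nm}}M_m$.
\end{proof}

\subsection{Diagrams}

Let $y$ be a standard Gaussian and $Y'$ an independent GUE matrix of size $N-1$. Let $\tilde p(y,Y')$ be the part of $p_\mu(y\oplus Y')$ of degree greater than $q/2$ in $y$. The GUE eigenvalue density gives the exact identity
\begin{equation}\label{weyl}
\frac{\E[p_\mu^+e^{\cF}]}{Z_N}=\frac1{(N-1)!}\cdot\frac{Z_{N-1}}{Z_N}\cdot\frac{\E\big[\det(y-Y')^2\,\tilde p(y,Y')\,e^{\cF(y\oplus Y')}\big]}{Z_{N-1}} .
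\end{equation}
We expand the right side by Wick's formula, using
\begin{equation}\label{det}
\det(y-Y')^2=y^{2N-2}\exp\Big(-2\sum_{k\ge1}\frac{\Tr Y'^k}{ky^k}\Big).
\end{equation}

\begin{defn}
A {\rm diagram} of size $m$ is a colored graph, possibly disconnected, whose ordinary vertices have total size $m$. It has the following extra structure.
\begin{itemize}
\item There are auxiliary vertices with $2N-2$ half-edges in all. These half-edges are red and have weight $1$. Some lie on {\rm determinant vertices}, of any valence $k\ge1$ and weight $-2/k$, with the usual symmetry factors. The others lie on distinguishable univalent vertices of weight $1$.
\item Each face, with its corners, is {\rm light} (weight $1$) or {\rm dark} (weight $N-1$). Corners at determinant vertices are dark, and those at the other auxiliary vertices are light.
\item Some components without auxiliary vertices are {\rm ghosts}, each of weight $-1$.
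\item Every component has a light face or a determinant vertex.
\item An edge outside the ghosts is {\rm mixed} if one of its sides is light and the other dark. All mixed edges are blue.
\end{itemize}
The weight of a diagram includes an overall factor $1/(N-1)!$. Its {\rm defect} is the number of corners that are dark or lie in a ghost.
\end{defn}

Light faces carry the matrix index $1$, and dark faces carry the indices $2,\dots,N$. Division by $Z_{N-1}$ in \eqref{weyl} removes the entirely dark components without determinant vertices. The factor $Z_{N-1}/Z_N$ produces the ghosts.

Let $\mathcal A$ be the set of diagrams with a giant outside the ghosts, more than half of whose red half-edges are light. By Lemma \ref{typical}, Proposition \ref{dominant} and \eqref{weyl}, $P_m(N)$ is the total weight of $\mathcal A$ up to a negligible error. We now replace $\mathcal A$ by a set defined without any reference to clusters.

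\begin{prop}\label{defect}
Up to a negligible error, $P_m(N)$ is the total weight of the set $\mathcal B$ of diagrams of size $m$ with defect at most $7\theta m$.
\end{prop}

\begin{proof}
Given a diagram, pair its auxiliary half-edges in a fixed way, erase the auxiliary vertices and join the red edges accordingly. This gives a colored graph $G$ of size $m$. For given auxiliary vertices, each $G$ comes from at most $(Cm)^{N-1}$ matchings. Call the diagram typical if $G$ is typical.

Consider a matching with $F$ faces, $c'$ components and $n$ determinant vertices. The choices of shades and ghosts have total absolute weight at most $(2N)^{F-c'}4^{c'}N^n$, and $c'\le c(G)+3N$. With the factor $N^n$ included, the choices of determinant vertices have total absolute weight $\sum_{b\le2N-2}\binom{2N+b-1}b\le16^N$. Also $(Cm)^{N-1}/(N-1)!\le e^{C\sqrt{Nm}}$. For $h=1$ and for $h=\sqrt f$, Lemma \ref{rematch} therefore gives
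\begin{equation}\label{transfer}
\sum_{\rm diagrams}|{\rm weight}|\;h(G)\le e^{C\sqrt{Nm}}\sum_Gw(G)4^{c(G)}h(G).
\end{equation}
By Cauchy--Schwarz and Lemmas \ref{cuts} and \ref{typical}, the atypical diagrams are negligible.

The proof of \eqref{transfer} did not use the rule that mixed edges are blue. Dropping this rule multiplies the absolute weight by $K_{ab}/B_{ab}\ge1+\rho$ for each mixed edge. So, by \eqref{transfer} with $h=1$, the diagrams with more than $\gamma m/4J$ mixed edges are negligible too. We show that $\mathcal A$ and $\mathcal B$ agree on the remaining diagrams.

Take one in $\mathcal B$. Its giant has more than $7\theta m$ corners, so it is not in a ghost. At most $7\theta m<\rho m/4\le q/2$ of its red half-edges are dark. So the diagram is in $\mathcal A$.

Take one in $\mathcal A$. Let $U$ be the set of ordinary vertices that are entirely dark or lie in a ghost. Any other vertex with a dark corner is auxiliary or meets a mixed edge. The vertices meeting mixed edges have at most $\gamma m/2$ half-edges in all. Hence $\partial U\le\gamma m/2+2N\le\gamma m$ in $G$. The complement of $U$ has more than $\rho m/4$ half-edges, so its size exceeds $\theta m$. Now \eqref{expander} forces $|U|<\theta m$. The defect is therefore at most $6\theta m+\gamma m/2+2N\le7\theta m$.
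\end{proof}

\section{The Effective Potential}\label{effective}

\subsection{Patches}

In a diagram, cut into two {\it legs} every edge outside the ghosts that has two light sides. The pieces are isolated vertices with only light corners, and connected pieces of positive defect. We call the latter {\it patches}.

Light faces have weight $1$. So gluing the legs again is an expectation over two independent Gaussians, namely $y$ and the vector $\omega=((X_a^B)_{11})_a$, which has covariance $B$. Put
\[
\zeta=t(\omega+\sqrt\delta\,y\one),\qquad z=ty .
\]
Let $\cU$ be the total weight of all patches. Here a leg of spin $a$ carries $\zeta_a/t$, an ordinary vertex of valence $j$ carries $t^{j-2}$, and a determinant vertex of valence $k$ carries $y^{-k}$. Let braces select the terms of defect at most $7\theta m$. By the exponential formula, the total weight of $\mathcal B$ is
\begin{equation}\label{master}
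\frac1{(N-1)!}\,\E\,[t^{2m}]\Big(y^{2N-2}\,e^{W(\zeta)/\hbar}\,\{e^{\cU}\}\Big).
\end{equation}
The terms of $e^{\cU}$ whose determinant vertices have total valence above $2N-2$ cancel, because \eqref{det} is a polynomial in $y$. They cancel for each value of the defect separately, since dark corners can be counted by inserting ${\rm diag}(1,\sigma,\dots,\sigma)$ at every corner. Thus $y^{2N-2}\{e^\cU\}$ is a polynomial in $t,\omega,y$.

Suppose a patch has $k$ edges, $n$ ordinary vertices, $n'$ determinant vertices, $F'$ dark faces, $F''$ other faces and genus $h$. Its {\it order} is
\begin{equation}\label{order}
r=k-n-F'+1=2h+(F''+n'-1)\ge2h .
\end{equation}
Its weight is $\hbar^{r-1}\tilde x^{F'}$ times a monomial in $\zeta$ and $1/z$, where $\tilde x=(N-1)\hbar$. So
\[
\cU=\sum_{r\ge0}\hbar^{r-1}\Phi_r(\zeta,z,\tilde x).
\]
The order is at most $k$, and $k$ is at most the defect. Patches of order $0$ or $1$ have a dark face, so $\Phi_0$ and $\Phi_1$ vanish at $\tilde x=0$.

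\begin{lem}\label{patches}
For each $R>1$ there is $C$ with the following property. Give every patch an extra factor $\sigma^{\rm defect}$, with $\sigma>0$. Suppose that $\sigma$, $\|\zeta\|$ and $1/|z|$ are at most $R$, that $|\tilde x|\le1/C$, and that $\sigma BT(|\zeta|)$ has spectral radius at most $1-1/R$. Then the absolute values of the terms of $\Phi_r$ sum to at most $C^{r+1}r!$.
\end{lem}

\begin{proof}
An ordinary vertex of a patch keeps at least two of its half-edges. If it keeps exactly two, they bound its only dark corner, and both lie on mixed edges, which are blue. Cycles of such vertices contribute $-\tilde x\log\det(1-\sigma BT(\zeta))$ to $\Phi_0$.

In every other patch, replace each maximal chain of such vertices by one edge. The chains contribute at most $\sum_iB(\sigma T(|\zeta|)B)^i\le C$ per edge. The reduced patch has the same order, and its ordinary vertices have valence at least $3$. Its number $k$ of edges therefore satisfies $k\le3(k-n)<3(r+F')$.

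There are at most $5^{2k}(4h-1)!!$ rooted maps of genus $h$ with $k$ edges. To see this, choose a spanning tree and a disjoint spanning tree of the dual, and walk around the former. The two trees give two systems of parentheses, and only the pairing of the other $4h$ half-edges remains to be recorded.

The spins, colors, shades and legs contribute at most $C^k$, and $2h\le r$ by \eqref{order}. So the patches with given $r$ and $F'$ total at most $C^{r+F'}r!\,|\tilde x|^{F'}$. Now sum over $F'$.
\end{proof}

Let $\xi$ be an instanton and put $\bar z(\zeta)=\sqrt\delta\,\one^TK^{-1}\zeta$. Since $K^{-1}\xi=\nabla W(\xi)$, we have $\bar z(\xi)>0$ and
\[
BT(\xi)\,\xi=\xi-\sqrt\delta\,\bar z(\xi)\one<\xi\qquad\text{in every coordinate}.
\]
So $BT(\xi)$ has spectral radius less than $1$. Lemma \ref{patches} therefore applies with some $\sigma>1$ whenever $(|\zeta|,|z|)$ is close to $(\xi,\bar z(\xi))$ and $\tilde x$ is small. In particular all the $\Phi_r$ are holomorphic there.

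\subsection{Proof of Theorem \ref{T1}}\label{action}

Let $\varsigma=\det B/\det K$. In the variables $(\zeta,z)$, the Gaussian measure times $e^{W(\zeta)/\hbar}$ is $e^{-\cV_0/\hbar}d\varpi$, where
\[
\cV_0=V(\zeta)+\frac{(z-\bar z(\zeta))^2}{2\varsigma},\qquad d\varpi=\frac{d\zeta\,dz}{(2\pi\hbar)^{(d+1)/2}\sqrt{\det B}} .
\]
Substituting $X_a=X^B_a+\sqrt\delta Y$ adds a Gaussian integration, which does not change a normalized Laplace expansion. On the lifted critical manifold $Y$ is a nonzero multiple of $\Pi$. It has a simple top eigenvalue there, so the passage to $y\oplus Y'$ in \eqref{weyl} is a local change of variables. Integrating all the entries other than $\omega$ and $y$ produces the patches. Hence $\mathcal I_\xi$ is the Laplace expansion at $(\xi,\bar z(\xi))$ of
\begin{equation}\label{local}
\frac{\hbar^{1-N}}{\Gamma(N)}\int z^{2N-2}e^{-\cV_0/\hbar+\cU}d\varpi
=\frac{\hbar^{1-N}}{\Gamma(N)}\int \mathcal G\,e^{-\cV/\hbar}\,(1+O(\hbar))\,d\varpi .
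\end{equation}
Here we have put $x=N\hbar$, so that $\tilde x=x-\hbar$, and
\[
\cV=\cV_0-2x\log z-\Phi_0(\zeta,z,x),\qquad \mathcal G=z^{-2}\exp(\Phi_1-\partial_x\Phi_0).
\]
The term $O(\hbar)$ is a formal series whose coefficients are holomorphic in $(\zeta,z,x)$.

By \eqref{ND}, $\cV$ has a nondegenerate critical point that depends analytically on $x$. Let $\cV_c(x)$ be the critical value. Expanding at fixed $x$ turns the integral in \eqref{local} into $e^{-\cV_c(x)/\hbar}\sum_{k\ge0}\hbar^kc_k(x)$, with all $c_k$ analytic at $0$. From the cycles in Lemma \ref{patches} we read off
\[
\cV_c(0)=A_0,\qquad \cV_c'(0)=-\log\beta,\qquad c_0(0)=\frac1{\beta\sqrt{\Delta_\xi}},\qquad\text{where}\quad\beta=\frac{\bar z(\xi)^2}{\det(1-BT(\xi))}>0 .
\]

The invertible matrix $1-BT$ is a rank one perturbation of $1-KT$, whose right and left null vectors are $\xi$ and $K^{-1}\xi$. Hence $\det(1-BT)=\det'(1-KT)\,\bar z(\xi)^2/\xi^TK^{-1}\xi$. So the zero eigenvalue is simple and $\beta=\beta_\xi$.

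Finally take the logarithm and set $x=N\hbar$. A monomial $x^i\hbar^{r-1}$ becomes $N^i\hbar^{i+r-1}$. This gives the stated form of $\mathcal I_\xi$ and the bound on $\deg Q_k$. It also gives
\begin{equation}\label{AS}
A_\xi(x)=x\log x-x+\cV_c(x),\qquad S_\xi(x)=\sqrt{x/2\pi}\;c_0(x),
\end{equation}
which proves the convergence. \qed

\subsection{Steepest Descent}\label{descent}

Regard $L=-A(N\hbar)/\hbar$ as a function of $(s_1,s_2)=(\log\hbar,\log N)$, and denote its partial derivatives by subscripts.

\begin{prop}\label{integerN}
There is $\varepsilon>0$ such that, uniformly for $D\mid2m$ and integers $N$ with $N/m$ in a compact subset of $(0,\varepsilon)$,
\[
P_m(N)\sim\frac{D\,\hbar^{1/2-m}S(N\hbar)\,e^{L}}{\sqrt{2\pi|L_{11}|}} .
\]
Here $\hbar$ is the solution of $L_1=m$ with $m\hbar$ close to $A_0$. It maximizes $L-ms_1$ in that range.
\end{prop}

Since $A<A_0$, the right side is at least $m^{-C}M_m$. Negligible terms are exponentially small in comparison.

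\begin{proof}
By Proposition \ref{defect} it suffices to evaluate \eqref{master}. Put
\[
\omega+\sqrt\delta y\one=\sqrt m\,u,\qquad y=\sqrt m\,v,\qquad t=\tau/\sqrt m ,
\]
so that $\zeta=\tau u$, $z=\tau v$ and $\hbar=\tau^2/m$. For each real $(u,v)$ we extract the coefficient by Cauchy's formula on a circle $|\tau|=\tau(u)$. Leave aside the factor $y^{2N-2}\{e^\cU\}/(N-1)!$ and a fixed power of $m$. The integrand is then $m^me^{m\Theta}$, with
\[
\Theta=-\tfrac12u^TK^{-1}u-\frac{(v-\bar z(u))^2}{2\varsigma}+\tau^{-2}W(\tau u)-2\log\tau .
\]
Fix small neighborhoods of the points $\pm(\xi,\bar z(\xi))/\sqrt{A_0}$. We choose $\theta$ after these neighborhoods, and $\varepsilon$ last.

We shall use Lemma \ref{patches} with $\tau$ bounded. Patches of defect at most $7\theta m$ have order at most $7\theta m$. For small $\theta$, those of order $r\ge2$ therefore have total absolute weight
\begin{equation}\label{higher}
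\sum_{2\le r\le7\theta m}C^{r+1}r!\,m^{1-r}=O(1/m).
\end{equation}
Those of order $0$ and $1$ have total absolute weight $O(N)$.

{\it Outside the neighborhoods.} For large $u$ take $\tau(u)=c/\|u\|$. For bounded $u$, Lemma \ref{variational} and compactness allow us to choose $\tau(u)$ from a finite set. In this way we get
\[
m^m|e^{m\Theta}|\le M_m\,e^{-cm(1+\|u\|^2+v^2)},
\]
with $\tau$ and $\zeta$ bounded and with $c$ independent of $\theta$. Only nonnegative powers of $y$ occur in $y^{2N-2}\{e^\cU\}$. So in bounding it we may replace $|z|$ by $\max(|z|,1)$. Lemma \ref{patches} with a small fixed $\sigma$ now gives
\[
\frac{|y^{2N-2}\{e^\cU\}|}{(N-1)!}\le\sigma^{-7\theta m}e^{C\sqrt{Nm}}(1+\|u\|+|v|)^{2N}.
\]
For small $\theta$ this region is negligible.

{\it Inside the neighborhoods.} Let $\tau(u)$ be the minimizer in the definition of $\psi$. Lemma \ref{patches} applies on the whole circle with some $\sigma>1$. Together with \eqref{higher} it gives
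\[
\{e^\cU\}=e^{\{\cU\}}+O(\sigma^{-7\theta m}e^{CN}),\qquad \{\cU\}=\hbar^{-1}\Phi_0+\Phi_1+O(1/m).
\]
The first error makes a negligible contribution. The second estimate holds on a fixed complex neighborhood of the contour.

On the contour, ${\rm Re}\,\Theta$ is maximal exactly where $(u,v)=\pm(\xi,\bar z(\xi))/\sqrt{A_0}$ and $\tau^D>0$. These maxima are nondegenerate, by Lemma \ref{variational} and the positivity of the coefficients of $W$. The integrand is invariant under $\tau\mapsto e^{2\pi i/D}\tau$ and under $(u,v,\tau)\mapsto-(u,v,\tau)$. So each instanton gives $2D$ equal contributions. As $dt/t=d\hbar/2\hbar$, their sum is
\[
D\int\frac{d\hbar}{2\pi i\,\hbar^{m+1}}\ \frac{\hbar^{1-N}}{\Gamma(N)}\int\mathcal G\,e^{-\cV/\hbar}\,(1+O(1/m))\,d\varpi ,
\]
taken over the part of the contour near the maximum at which $u$ and $\tau$ are positive.

Up to a constant, the phase is $m$ times a holomorphic perturbation of $\Theta$ of size $O(\varepsilon)$. For small $\varepsilon$ the method of steepest descent applies uniformly. The saddle is real, and its contribution is positive by continuity from the unperturbed case. Evaluate the Gaussian factor first in $(\zeta,z)$ and then in $s_1$. By \eqref{AS} and Stirling's formula, the result is the stated expression with $A_\xi,S_\xi$ in place of $A,S$.

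If $A_\xi\not\equiv A$, then $A_\xi>A$ for small $x>0$, and the contribution of $\xi$ is exponentially smaller. Summing over the other instantons completes the proof.
\end{proof}

\section{Asymptotic Enumeration}\label{enumeration}

\subsection{Decay at Complex $N$}

\begin{prop}\label{decay}
Under the conditions of Proposition \ref{integerN}, with $\varepsilon$ small enough, there is $c'>0$ depending on the compact set such that, for all real $\varphi$,
\[
|P_m(Ne^{i\varphi})|\le P_m(N)\big(e^{-c'm\sin^2\varphi}+e^{-c'm}\big).
\]
\end{prop}

\begin{proof}
By Lemma \ref{typical} we may discard the colored maps without a giant. In the others, cut the red edges that have both ends in the giant. This leaves a connected graph $G'$ with $q'\ge3\rho m/8$ legs. Every pairing of these legs gives a map with the same giant and the same $G'$.

Call a face that carries legs {\it active}, and call its number of legs its {\it length}. Reveal the pairing one edge at a time. While there are at least two active faces, take the first leg of a shortest one and reveal its partner. Stop when at most one active face remains. If $2k>0$ legs are left, the sum over their pairings contributes the factor
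\[
\E\Tr Y^{2k}=(2k-1)!!\,\mathsf T_k(N).
\]
This writes the remaining part of $P_m$ as a sum over histories, and the identity is one of polynomials in $N$.

{\it Histories with at most $q'/4$ steps.} Here $k\ge q'/4$. The Harer--Zagier recurrence \cite{HZ} reads
\[
(k+1)\mathsf T_k=2N\mathsf T_{k-1}+(k-1)\mathsf T_{k-2},\qquad\mathsf T_0=N,\quad\mathsf T_1=N^2 .
\]
So $\mathsf T_k$ is a positive multiple of $N\det(N-i\mathsf J)$, where $\mathsf J$ is the $k\times k$ Jacobi matrix with zero diagonal and off-diagonal entries $\frac12\sqrt{l(l+1)}$, $1\le l<k$. (That its zeros are imaginary is well known \cite{Sta}.)

The eigenvalues of $\mathsf J$ are symmetric about $0$ and at most $k$ in modulus. Their squares sum to $(k^3-k)/6$. Hence at least $ck$ of them lie in $[k/3,k]$. Since $N\asymp k$, each such eigenvalue $\lambda_l$ satisfies
\[
|N^2e^{2i\varphi}+\lambda_l^2|\le(N^2+\lambda_l^2)\,e^{-c''\sin^2\varphi}
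\]
for some $c''>0$. These histories give the first term of the bound.

{\it Longer histories.} We show that they are negligible at $\varphi=0$. Choose the pairing uniformly. Put $\pi(\ell)=\sqrt2+N/(\ell+1)^2$. Let $\Psi$ be the product of $\pi(\text{length})$ over the active faces and over the faces closed so far, which have length $0$.

Suppose that $n$ legs lie on $b\ge2$ active faces, and that the chosen face has length $\ell$. If the partner lies on another face, of length $\ell'$, the two merge into one of length $\ell+\ell'-2$. This multiplies $\Psi$ by at most $1/\sqrt2$. For $\ell\ge2$ this holds because $\pi$ is decreasing, and for $\ell=1$ the factor is at most $16/N$.

Otherwise the face splits, which has probability $(\ell-1)/(n-1)\le1/b$. The possible splittings satisfy
\[
\sum_{\ell_1+\ell_2=\ell-2}\pi(\ell_1)\pi(\ell_2)\le\big(\sqrt2\,(\ell-1)+CN\big)\,\pi(\ell).
\]
When $b=2$, a merge stops the process. So in one step the expectation of $\Psi\cdot\mathbf 1_{\{\text{not stopped}\}}$ is multiplied by at most
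\[
\max\Big(\frac{\sqrt2}2,\ \frac{\sqrt2}3+\frac2{3\sqrt2}\Big)+\frac{CN}n\le0.95\Big(1+\frac{C'N}n\Big).
\]
The product of the factors $1+C'N/n$ over all $n\le q'$ is at most $e^{C\sqrt{Nm}}$.

Initially $\Psi$ is at most $N$ to the number of active faces. A closed face has weight $N\le\pi(0)$. The last step closes at most two faces, and $\mathsf T_k(N)\le Ne^{C\sqrt{Nm}}$ by Lemma \ref{rematch}. So the long histories of $G'$ weigh at most
\[
0.95^{q'/4}\,e^{C\sqrt{Nm}}\,w(G')N^{F(G')}(q'-1)!!,
\]
where $F(G')$ counts all the faces of $G'$. By Lemma \ref{mass} with $\nu=\mu$, the sum over $G'$ is negligible.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Let $m=2g-2+F$. Since $2m=\sum_j(j-2)n_j$, there are no maps unless $D\mid2m$. Put $\hbar_0=A(x)/2g$ and $N_0=x/\hbar_0$. At this point,
\begin{equation}\label{derivs}
L=-2g,\qquad L_1=m+2,\qquad L_2=F,\qquad L_{11}L_{22}-L_{12}^2=-(2g)^2H(x).
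\end{equation}
If $\alpha_0$ is small, then $L_{11}<0$ and $N_0/m$ stays in a compact subset of $(0,\varepsilon)$.

Let $N$ be the integer nearest to $N_0$. Let $\mathsf F$ be the random variable with generating function $P_m(N\,\cdot)/P_m(N)$. As a function of $s_2$, the exponent $\max_{s_1}(L-ms_1)$ has first derivative $F+O(1)$ at $\log N$. Its second derivative is
\[
\Sigma^2=L_{22}-L_{12}^2/L_{11}\asymp m,
\]
and its third derivative is $O(m)$ nearby.

Fix a real $s$ and apply Proposition \ref{integerN} at the integer $Ne^{s'/\Sigma}$ nearest to $Ne^{s/\Sigma}$. Then $s'\to s$ and $\E e^{s'(\mathsf F-F)/\Sigma}\to e^{s^2/2}$. By convexity the moment generating functions converge at every fixed $s$. So $(\mathsf F-F)/\Sigma$ is asymptotically standard normal.

The variable $\mathsf F-F$ takes even values. Proposition \ref{decay} justifies dominated convergence in the Fourier inversion formula:
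\[
\frac{\kappa_{g,F}N^F}{P_m(N)}=\frac1\pi\int_{-\pi/2}^{\pi/2}\E e^{i\varphi(\mathsf F-F)}d\varphi\sim\frac2{\sqrt{2\pi}\,\Sigma}.
\]
Together with Proposition \ref{integerN} this gives
\[
\kappa_{g,F}\sim\frac{D\,\hbar^{1/2}S(N\hbar)\,e^{L-ms_1-Fs_2}}{\pi\sqrt{|L_{11}L_{22}-L_{12}^2|}} .
\]
The point $(s_1,s_2)$ is within $O(1/m)$ of $(\log\hbar_0,\log N_0)$, where the exponent has gradient $O(1)$. So we may evaluate there instead. By \eqref{derivs},
\[
\kappa_{g,F}\sim\frac{D\,S(x)}{2\pi g\sqrt{H(x)}}\Big(\frac{2g}{A(x)}\Big)^{2g-5/2}e^{-2g}x^{-F}.
\]
Since $\Gamma(2g-\frac52)\sim\sqrt{2\pi}\,(2g)^{2g-3}e^{-2g}$, this is the stated formula. \qed

\subsection{Proof of Theorem \ref{T2}}

Apply Lemma \ref{rematch} with the real value $N=F^2/m$, and then Lemma \ref{cuts}. For large $g$ and all $F\ge1$ we obtain
\begin{equation}\label{crude}
\kappa_{g,F}\le m^C\Big(\frac{Cm}{F^2}\Big)^FM_m\le m^C\Big(\frac{2g}{eA_0}\Big)^{2g}\Big(\frac{C'm}F\Big)^{2F}.
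\end{equation}
Fix $\alpha\in(0,\alpha_0)$. Choose $x_0$ so that $-2xA'(x)/A(x)<\alpha$ and $x\,(C'(2+\alpha)/\alpha)^2\le\frac12$ for $0<x<x_0$. Fix such an $x$.

By \eqref{crude}, the terms of $E_g(x)$ with $F\ge\alpha g$ sum to at most $g^C(2g/eA_0)^{2g}$. Since $A(x)<A_0$, this is exponentially smaller than the claimed equivalent. The same holds for the terms with $F\le\alpha'g$, once $\alpha'>0$ is small enough in terms of $x$.

Theorem \ref{T3} applies to the remaining terms. After removing $\Gamma(2g-\frac52)$, the exponential part of $\kappa_{g,F}x^F$ is
\[
\exp\min_{x'}\big(-2g\log A(x')-F\log(x'/x)\big),
\]
with the minimum over small $x'>0$. The exponent is strictly concave in $F$. It is largest when the minimizer is $x'=x$, and there its second derivative is $-1/(2gH(x))$. The admissible values of $F$ form a progression of step $D/\chi$. Laplace's method therefore multiplies the peak term by $(\chi/D)\sqrt{4\pi gH(x)}$, which gives the theorem. \qed

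\appendix

\section{Proof of Lemma \ref{variational}}\label{app}

The function $\phi$ is upper semicontinuous. Taking $\tau=c/\|u\|$ with $c$ small shows that $\phi(u)\le-c\|u\|^2$ for large $u$. So $\phi$ has a maximizer $u$. We first show that $u$ or $-u$ has positive coordinates.

The function $\psi$ is nondecreasing and convex in the variables $\log|u_a|$. Where it is finite, it is strictly increasing along rays. So there is a nonzero vector $\pi\ge0$, supported where $u_a\ne0$, such that
\[
\psi(v)\ge\psi(u)+\sum_a\pi_a\log(v_a/|u_a|)\qquad\text{for all }v\in(0,\infty)^d .
\]
Let $h\ge0$, with the same support as $\pi$, minimize $\frac12h^TKh-\sum_a\pi_a\log h_a$. Then $v=Kh$ has positive coordinates and $h_av_a=\pi_a$. Put $\tilde h_a=h_a\,{\rm sgn}\,u_a$ and $r_a=|u_a|/v_a$. Since $K$ is positive definite with positive entries,
\[
\tfrac12u^TK^{-1}u\ \ge\ \tilde h\cdot u-\tfrac12\tilde h^TK\tilde h\ \ge\ \sum_a\pi_ar_a-\tfrac12\sum_a\pi_a .
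\]
Also $v^TK^{-1}v=\sum_a\pi_a$. Hence
\[
\phi(u)-\phi(v)\le\sum_a\pi_a(\log r_a-r_a+1)\le0 ,
\]
and equality must hold throughout. This forces $u=K\tilde h$ and $\tilde h=\pm h$, so $u=\pm v$.

For $u\in(0,\infty)^d$ the minimum defining $\psi$ is unique and nondegenerate. So the positive critical points of $\phi$ correspond to the critical points of
\[
-\tau^{-2}V(\zeta)-\log\tau^2,\qquad\zeta=\tau u .
\]
These are the pairs with $\nabla V(\zeta)=0$ and $\tau^2=V(\zeta)$. Every positive critical point of $V$ occurs, because there $V(\zeta)=\sum_j(j/2-1)W_j(\zeta)>0$. The critical value is $-1-\log V(\zeta)$, so the positive maximizers correspond exactly to the instantons.

At an instanton $\xi$, the Hessian in the variables $(\zeta,\log\tau^2)$ is block diagonal, with blocks $-V''(\xi)/A_0$ and $-1$. It is invertible under \eqref{ND}. In the variables $(u,\tau)$, the Hessian of $\phi$ is its Schur complement, and so it is invertible too. \qed

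\end{document}
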